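\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introprop}[introthm]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{Question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\MR}{\mathsf{M}\mathbb{R}}
\newcommand{\kR}{\mathsf{k}\mathbb{R}}
\newcommand{\MU}{\mathsf{MU}}
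\newcommand{\MO}{\mathsf{MO}}
\newcommand{\HZ}{\mathsf{H}\Z}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\Be}{\mathsf{Be}}
\newcommand{\FSyn}{\mathsf{FSyn}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\veff}{\mathsf{veff}}
\newcommand{\alg}{\mathsf{alg}}
\newcommand{\Res}{\mathsf{Res}_{\C/\R}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} \emph{#2}}

\begin{document}

\title[Algebraizable classes and real Betti realization]{Algebraizable cohomology classes and the real Betti realization of algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A mod 2 cohomology class of a closed manifold is algebraizable if it is dual to an algebraic cycle on some real algebraic model of the manifold. We prove that the algebraizable classes are exactly those that lift to Real cobordism, and that a single model makes all of them algebraic. They therefore form a ring which depends only on the homotopy type. In degree 3, a class is algebraizable if and only if its integral Bockstein is the class $p_1/2$ of a spin vector bundle. For the proof, we compute the real realization of the infinite loop spaces of algebraic cobordism from the very effective slice tower, and we show that the stable real locus of a Hilbert scheme of points has algebraic homology.
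\end{abstract}
\keywords{Real Betti realization, algebraic models, algebraizable classes, Real cobordism, Hilbert schemes.}

\maketitle
\tableofcontents

\section*{Introduction}

By the theorem of Nash and Tognoli \cite{Nash,Tog}, every closed smooth manifold $M$ has an \emph{algebraic model}: a smooth projective variety $X$ over $\R$, together with a diffeomorphism $M\cong X(\R)$. A subvariety of codimension $k$ in $X$ has a Borel--Haefliger class in $H^k(X(\R);\F)$ \cite{BH}, and these classes span the subgroup $H^k_\alg(X(\R))$ of \emph{algebraic classes}. This subgroup varies with the model. A class $x\in H^k(M;\F)$ is called \emph{algebraizable} if it is algebraic on at least one model of $M$. It is an old problem to decide which classes have this property, and in particular which manifolds have a model on which every class is algebraic.

Benedetti--Tognoli and Akbulut--King showed that Stiefel--Whitney classes of vector bundles and classes dual to submanifolds can be made algebraic simultaneously \cite{BT,AK}. Benedetti and Ded\`o found the first non-algebraizable classes \cite{BD}, and Teichner found some on manifolds of dimension 6 \cite{Tei}. These examples lie in degree 2, where the algebraizable classes are the classes $w_2$ of oriented vector bundles. Higher degrees were studied by Kucharz \cite{Kuc} and by Benoist \cite{Ben}. Benoist used Steenrod operations to obtain new non-algebraizable classes, as well as algebraizable classes beyond those given by bundles and submanifolds. As far as we know, no necessary and sufficient condition was available in any degree $k\geq3$. We are also not aware of an earlier proof that a sum of algebraizable classes is algebraizable.

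Betti realization provides a necessary condition. A cycle on $X$ lifts to algebraic cobordism $\MGL$ by resolution of singularities. The $C_2$-equivariant realization of $\MGL$ is Real cobordism $\MR$, and its real realization is $\MO$. Hence an algebraizable class lies in the image of the composite
\[ \mu:\MR^{2k,k}(M)\longrightarrow \MO^k(M)\longrightarrow H^k(M;\F), \]
where $C_2$ acts trivially on $M$. This is the real analogue of the obstruction used by Totaro over $\C$ \cite{Tot}. Our main result is that there is no other obstruction.

\begin{introthm}[Theorem \ref{thm:criterion}]\label{introA}
Let $M$ be a closed smooth manifold. A class in $H^k(M;\F)$ is algebraizable if and only if it lies in the image of $\mu$. There is a model of $M$ on which all algebraizable classes, of all degrees, are algebraic.
\end{introthm}

Thus the algebraizable classes form a subring, which is preserved by pullback along continuous maps and does not depend on the smooth structure. Moreover, $M$ has a model with totally algebraic cohomology exactly when $\mu$ is surjective. We deduce Theorem \ref{introA} from a stronger statement about the algebraic cobordism groups $\Omega^k$ of Levine and Morel.

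\begin{introthm}[Theorem \ref{thm:model}]\label{introB}
Every closed smooth manifold $M$ has a model $X$ such that the realization maps
\[ \Omega^k(X)\longrightarrow \MR^{2k,k}(M)\qquad\text{and}\qquad \Omega^k(X_\C)\longrightarrow \MU^{2k}(M) \]
are surjective for all $k\geq0$.
\end{introthm}

The second map also determines which integral classes come from complex algebraic cycles on some model (Corollary \ref{cor:complex}). In degree 3, the criterion of Theorem \ref{introA} can be expressed by vector bundles.

\begin{introthm}[Theorem \ref{thm:three}]\label{introC}
A class $x\in H^3(M;\F)$ is algebraizable if and only if its integral Bockstein $\beta x\in H^4(M;\Z)$ is the spin characteristic class $\frac{p_1}{2}(V)$ of a spin vector bundle $V$ on $M$.
\end{introthm}

The proofs rest on the following two computations. In the second one, $\HH$ is the Hilbert scheme of finite local complete intersections in $\PP^r\times\A^\infty$, stabilized by adding points.

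\begin{introprop}[Proposition \ref{prop:loop}]\label{introD}
For all $k\geq0$, the equivariant Betti realization of the motivic space $\Omega^\infty\Sigma^{2k,k}\MGL$ is the $C_2$-space $\Omega^\infty\Sigma^{2k,k}\MR$.
\end{introprop}

\begin{introprop}[Proposition \ref{prop:gamma}]\label{introE}
The groups $H_*(\HH(\R);\F)$ are spanned by fundamental classes of regular maps from products of real projective spaces.
\end{introprop}

\noindent\textbf{Strategy for the proof of Theorem \ref{introB}.}
A map from $M$ to the real locus of a variety becomes regular on some model as soon as its bordism class is algebraic. We therefore need a smooth variety whose real locus classifies Real cobordism and has algebraic homology.

Elmanto, Hoyois, Khan, Sosnilo and Yakerson described the motivic infinite loop spaces of $\MGL$ by Hilbert schemes \cite{EHKSY2}, so the task is to compute their real realizations. For this we borrow the method of Bannwart's computation of the real realization of very effective Hermitian K-theory \cite{Ban}. The $j$-th stage of the very effective slice tower has a $j$-connective realization, and the layers are built from motivic cohomology, whose realization is known. We apply this method to infinite loop spaces instead of spectra. As in \cite{Ban}, the 2-local part and the part away from 2 are then treated separately. Here the first is handled by real points and the second by complex points.

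Two further ideas come from earlier work. The homology of the spaces $\Omega^\infty\Sigma^{2k,k}\MR$ was determined by Hill and Hopkins \cite{HH}, following Ravenel and Wilson \cite{RW}. We include a proof of the part that we need, which also covers connective Real K-theory. The use of such spaces in algebraization problems was proposed by Hopkins. Secondly, our representation of cobordism classes by finite covers is modeled on the flat pushforwards of divisors of Koll\'ar and Voisin \cite{KV}.

\medskip
\noindent\textbf{Organization of the article.}
Section \ref{sec:prelim} collects the facts that we use about realization functors, Real cobordism and algebraic models. Section \ref{sec:loop} proves Proposition \ref{introD}, applies it to Hilbert schemes, and computes the homology of the resulting spaces. Section \ref{sec:main} proves Proposition \ref{introE} and the three theorems. An index of notation follows.

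\medskip
\noindent\textbf{Conventions and prerequisites}
\begin{itemize}[leftmargin=*]
\item Manifolds are smooth. Varieties are quasi-projective over $\R$, and may be disconnected. Weil restriction is denoted by $\Res$.
\item Equivariant spaces and spectra are genuine. We write $S^{p,q}$ both for the motivic sphere and for the representation sphere $S^{(p-q)+q\sigma}$, where $\sigma$ is the sign representation.
\item We write $\LL=\Omega^*(\operatorname{Spec}\R)=\pi_{2*}\MU$ for the Lazard ring. For the basic properties of $\Omega^*$ we refer to \cite{LM}.
\item A prime denotes the component of the base point of an infinite loop space.
\end{itemize}

\section{A few preliminaries}\label{sec:prelim}

This section contains no new results. It fixes notation and states the theorems on which the rest of the article relies.

\subsection{Recollections about Betti realization}

The functor $X\mapsto X(\C)$, with its conjugation action, extends to a functor $\Be$ from presheaves on smooth real varieties to $C_2$-spaces. It preserves colimits and finite products, and it inverts motivic equivalences. The real realization $r_\R$ is the fixed point space of $\Be$, and the complex realization $r_\C$ is its underlying space. There is an induced colimit-preserving symmetric monoidal functor $\Be$ from $\SH(\R)$ to $C_2$-spectra \cite[\S4]{HO}. The real realization of a motivic spectrum $E$ is the spectrum of geometric fixed points $\Phi\Be(E)$.

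Let $\SH(\R)^\veff$ be the category of very effective spectra. It is generated under colimits and extensions by suspension spectra of smooth varieties. Hence, if $E$ is very effective, both the underlying spectrum and the fixed point spectrum of $\Be(E)$ are connective.

\subsection{Recollections about Real cobordism}

We have $\Be(\MGL)=\MR$ and $\Phi\MR=\MO$, compatibly with products and Thom classes (see \cite{HK,Ban2}). Let $\kR$ be connective Real K-theory. It receives the Real Todd orientation $\MR\to\kR$ and sits in a cofiber sequence
\begin{equation}\label{eq:bott}
\Sigma^{2,1}\kR\longrightarrow\kR\longrightarrow \mathsf{H}\underline{\Z}
\end{equation}
\cite{Dug}. Let $E$ be $\MR$ or $\kR$, with underlying spectrum $E^e$. Its bigraded homotopy groups are finitely generated, and by \cite{HK,Dug} they satisfy
\begin{equation}\label{eq:even}
\pi_{2j,j}E\xrightarrow{\ \cong\ }\pi_{2j}E^e,\qquad \pi_{2j-1,j}E=0\qquad(j\in\Z).
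\end{equation}

\begin{Def}
For $k\in\Z$, let $W_k=\Omega^\infty\Sigma^{2k,k}E$. Let $U_k$ be the underlying space of this $C_2$-space and $F_k$ its fixed point space. Unless we say otherwise, $E=\MR$.
\end{Def}

For a space $M$ with trivial action, $E^{2k,k}(M)=[M,F_k]$. The spectrum $\Phi E$ is connective with $\pi_0=\F$, so passing to geometric fixed points and truncating defines
\[ \mu:E^{2k,k}(M)\to(\Phi E)^k(M)\to H^k(M;\F). \]
For $E=\MR$ this is a ring homomorphism, and it factors through the corresponding map for $\kR$. The fiber of $(\Sigma^{2k,k}E)^{C_2}\to\Sigma^k\Phi E$ is a spectrum of homotopy orbits, which is $2k$-connective. So for $k\geq1$ the space $F_k$ is $(k-1)$-connected, and $\mu:F_k\to K(\F,k)$ is an isomorphism on $\pi_k$.

For $X$ smooth, realization gives maps $\Omega^k(X)\to\MGL^{2k,k}(X)\to\MR^{2k,k}(X(\C))$. They are compatible with products, pullbacks and projective pushforwards. Applying this to $X$ and to $X_\C$, and restricting to $X(\R)$, we obtain
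\[ \cl_\R:\Omega^k(X)\to\MR^{2k,k}(X(\R)),\qquad \cl_\C:\Omega^k(X_\C)\to\MU^{2k}(X(\R)). \]

\begin{Lemma}\label{lem:cycle}
Let $X$ be smooth and projective.
\begin{enumerate}[label=(\roman*)]
\item The image of $\mu\circ\cl_\R$ is $H^k_\alg(X(\R))$.
\item If $\cl_\C$ is surjective in degree $k$, then the image of $\cl_\R$ contains $2\cdot\MR^{2k,k}(X(\R))$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The group $\Omega^k(X)$ is generated by projective morphisms $f:Z\to X$ with $Z$ smooth. By compatibility with Thom classes, the image of $[f]$ in $\MO^k(X(\R))$ is the class of $Z(\R)\to X(\R)$. Its image in cohomology is the Borel--Haefliger class of $f_*[Z]$. Every subvariety has a resolution of singularities, which proves (i).

Pushforward along $X_\C\to X$ realizes to the transfer from $\MU$ to $\MR$. Restriction followed by transfer is multiplication by an element of $\pi_{0,0}\MR$ with underlying class $2$. This element is $2$ by \eqref{eq:even}, which proves (ii).
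\end{proof}

\subsection{Recollections about algebraic models}

Let $T$ and $Y$ be smooth varieties, with $T$ projective. A map $T(\R)\to Y(\R)$ is \emph{regular} if it is induced by a morphism $T^\circ\to Y$, where $T^\circ\subseteq T$ is an open subvariety containing $T(\R)$. The following is the relative form of the Nash--Tognoli theorem.

\begin{thm}[{\cite[Prop.\ 4.1]{BT}, \cite[\S2.8]{AK}}]\label{thm:NT}
Let $Y$ be a smooth variety and $f:M\to Y(\R)$ a continuous map from a closed manifold. Suppose that $f$ is bordant, in the unoriented sense, to a regular map. Then there is a model $X$ of $M$ on which $f$ is homotopic to a regular map.
\end{thm}

The theorem is often stated for projective $Y$, with approximation in place of homotopy. Our version follows by taking a smooth compactification, in whose real locus $Y(\R)$ is open.

Let $Y_1\to Y_2\to\cdots$ be a sequence of smooth varieties, and let $Y_\infty(\R)$ be the homotopy colimit of their real loci. A map to $Y_\infty(\R)$ is called regular if it comes from a regular map to some $Y_i(\R)$. We say that $Y_\infty(\R)$ has \emph{algebraic homology} if $H_*(Y_\infty(\R);\F)$ is spanned by classes $g_*[T(\R)]$, with $T$ smooth projective and $g$ regular. By the K\"unneth formula, this property passes to finite products.

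\begin{Cor}\label{cor:NT}
If $Y_\infty(\R)$ has algebraic homology, then every map from a closed manifold $M$ to $Y_\infty(\R)$ is homotopic to a regular map on some model of $M$.
\end{Cor}
\begin{proof}
Bordism classes whose fundamental classes span homology generate $\MO_*(Y_\infty(\R))$ as an $\MO_*$-module \cite[\S17]{CF}. Every element of $\MO_*$ is represented by the real locus of a smooth projective variety \cite{Mil}. So the given map is bordant to a regular one. By compactness, the bordism lies in some $Y_i(\R)$, and Theorem \ref{thm:NT} applies.
\end{proof}

\section{The real realizations of some infinite loop spaces}\label{sec:loop}

In this section we realize the spaces $F_k$ and $U_k$, up to products and components, as the real and complex points of a smooth ind-variety. We then compute the homology of $F_k$.

\subsection{The realization of \texorpdfstring{$\Omega^\infty\Sigma^{2k,k}\MGL$}{the infinite loop spaces of MGL}}

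For $E\in\SH(\R)$, the counit $\Sigma^\infty\Omega^\infty E\to E$ induces a natural map of $C_2$-spaces
\[ \theta_E:\Be(\Omega^\infty E)\longrightarrow\Omega^\infty\Be(E). \]

\begin{Prop}\label{prop:loop}
The map $\theta_E$ is an equivalence for $E=\Sigma^{2k,k}\MGL$, for all $k\geq0$.
\end{Prop}
\begin{proof}
We first treat the slices and then pass up the slice tower.

\step{1}{The map $\theta_E$ is an equivalence for $E=\Sigma^{2j,j}\HZ$ with $j\geq0$.}
By Voevodsky's cancellation theorem, $\Omega^\infty\Sigma^{2j,j}\HZ$ is the motivic localization of the reduced free presheaf with transfers on $(\PP^1)^{\wedge j}$. Its realization is the reduced free topological abelian group $\widetilde\Z[S^{2j,j}]$, compatibly with the bonding maps. This is the computation by symmetric powers in \cite[\S4.4]{HO}. Realization of spectra is computed levelwise, so $\Be(\HZ)$ is the $C_2$-spectrum associated with this sequence of spaces. The adjoint bonding maps
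\[ \widetilde\Z[S^{2j,j}]\longrightarrow\Omega^{2,1}\widetilde\Z[S^{2j+2,j+1}] \]
are equivariant equivalences by the equivariant Dold--Thom theorem \cite{dS}. Therefore $\widetilde\Z[S^{2j,j}]$ is already the space $\Omega^\infty\Sigma^{2j,j}\Be(\HZ)$, as claimed.

\step{2}{On very effective spectra, the cofiber of $\theta$ preserves colimits.}
Fix a subgroup $G\subseteq C_2$. The source and target of $\theta_E^G$ preserve finite products as functors of $E$. We may thus view $\theta_E^G$ as a map of connective spectra.

The functor $\Omega^\infty$ preserves sifted colimits on $\SH(\R)^\veff$ \cite[Cor.\ 3.5.15]{EHKSY1}, and $\Be(-)^G$ preserves colimits of motivic spaces. So the source of $\theta^G$ preserves finite sums and sifted colimits, hence all colimits. The target is $E\mapsto\Be(E)^G$, because this spectrum is connective. It preserves colimits as well. Thus the cofiber $C(E)$ of $\theta^G_E$ is a colimit-preserving functor from $\SH(\R)^\veff$ to connective spectra. In particular, $C(E)$ is $j$-connective for $E\in\Sigma^j\SH(\R)^\veff$.

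\step{3}{We conclude by the very effective slice tower.}
The very effective covers $\tilde f_j\MGL$ lie in $\Sigma^{2j,j}\SH(\R)^\veff\subseteq\Sigma^j\SH(\R)^\veff$. We have $\tilde f_0\MGL=\MGL$, and the cofiber of $\tilde f_{j+1}\MGL\to\tilde f_j\MGL$ is $\Sigma^{2j,j}\HZ\otimes\pi_{2j}\MU$ (\cite[Thm.\ 8.5]{Hoy} and \cite[\S5]{SO}). By Steps 1 and 2,
\[ C(\Sigma^{2k,k}\MGL)\simeq C(\Sigma^{2k,k}\tilde f_j\MGL) \]
for every $j$. The right-hand side is $j$-connective, so the left-hand side vanishes.
\end{proof}

\subsection{The realization of the Hilbert scheme}

Fix $r\geq1$ and a point $v_0\in\PP^r(\R)$. Let $H_{d,N}$ be the open subscheme of the Hilbert scheme of $\PP^r\times\A^N$ parametrizing local complete intersections of length $d$. Such subschemes are unobstructed, and their local equations can be deformed arbitrarily. It follows that $H_{d,N}$ and its universal family $\mathcal Z$ are smooth, and that reduced subschemes are dense in $H_{d,N}$.

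Appending a last coordinate equal to $0$ gives a morphism $H_{d,N}\to H_{d,N+1}$. Prepending a first coordinate equal to $0$ and adding the point $(v_0;1,0,\dots,0)$ gives a morphism $H_{d,N}\to H_{d+1,N+1}$. These morphisms commute. We write $\HH$ for the resulting ind-variety, presented by the cofinal sequence $H_{d,2d}$. Placing two subschemes in disjoint affine subspaces defines \emph{disjoint union} morphisms
\[ H_{d,N}\times H_{d',N'}\to H_{d+d',N+N'+1}. \]
Finally, put
\[ \mathbf F=F_0'\times F_1\times\dots\times F_r,\qquad \mathbf U=U_0'\times U_1\times\dots\times U_r. \]

\begin{Prop}\label{prop:hilb}
There are homotopy equivalences $\HH(\R)\simeq\mathbf F$ and $\HH(\C)\simeq\mathbf U$. For a finite complex $K$, disjoint union induces the resulting group structures on $[K,\HH(\R)]$ and $[K,\HH(\C)]$.
\end{Prop}
\begin{proof}
Let $\FSyn(\PP^r)$ be the stack of finite flat local complete intersections equipped with a map to $\PP^r$. It is a commutative monoid under disjoint union. By \cite[\S4.1]{EHKSY2}, very effective $\MGL$-modules are equivalent to grouplike motivic spaces with finite syntomic transfers. Comparing the free objects on $\PP^r$ gives a motivic equivalence
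\[ \FSyn(\PP^r)^{\mathsf{gp}}\simeq\Omega^\infty(\MGL\wedge\PP^r_+)\simeq\prod_{k=0}^r\Omega^\infty\Sigma^{2k,k}\MGL. \]
Let $\mathcal M=\coprod_d\mathcal M_d$ be the real realization of $\FSyn(\PP^r)$, graded by length. Realization commutes with group completion, since it preserves colimits and finite products. Proposition \ref{prop:loop} therefore gives $\mathcal M^{\mathsf{gp}}\simeq F_0\times\dots\times F_r$. It remains to identify the base point component of $\mathcal M^{\mathsf{gp}}$ with $\HH(\R)$.

\step{1}{We have $\mathcal M_d\simeq\operatorname{colim}_N H_{d,N}(\R)$.}
Consider the forgetful map from $\operatorname{colim}_NH_{d,N}$ to the length $d$ part of $\FSyn(\PP^r)$. Over an affine base, its fiber at $Z\to\PP^r$ is the presheaf of maps $j:Z\to\A^\infty$ which complete the given map to a closed immersion. This presheaf has a section $j_0$. It is $\A^1$-contractible: first move $j$ to coordinates not used by $j_0$, through injective linear maps, and then use the homotopy $(tj_0,(1-t)j)$. Hence the forgetful map is a motivic equivalence. Compare \cite[\S3.5]{EHKSY2}.

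\step{2}{Each $\mathcal M_d$ is connected.}
Let $N\geq1$. Reduced subschemes are dense in the manifold $H_{d,N}(\R)$. A pair of conjugate points can be moved close to a real point, and then deformed into two real points through the family $z^2=s$. Configurations of $d$ real points form a connected space, because $\PP^r(\R)\times\R^N$ is connected of dimension at least 2.

\step{3}{The cyclic permutation of $3v_0$ is trivial in $\pi_1\mathcal M_3$.}
The Hilbert scheme of three points on $\PP^1$ is $\PP^3$. Its universal family, with the constant map to $v_0$, defines a map $\PP^3(\R)\to\mathcal M_3$. On triples of distinct real points, this map factors through the map $B\Sigma_3\to\mathcal M_3$ given by the monoid structure. Rotating three points around the circle $\PP^1(\R)$ is a loop of such triples whose monodromy is a 3-cycle. The image of the 3-cycle thus comes from $\pi_1\PP^3(\R)=\Z/2$. Its order divides both 2 and 3, so it is trivial.

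\step{4}{We conclude.}
By Step 3 and the group completion theorem in the form \cite[Prop.\ 5.1]{BEHKSY}, inverting $v_0$ in $\mathcal M$ is computed by the telescope of adding $v_0$. By Step 2, inverting $v_0$ gives the group completion. By Step 1, the telescope is $\Z\times\HH(\R)$. This proves the real statements.

The complex statements are proved in the same way. Step 2 holds because $H_{d,N}$ is geometrically irreducible, and Step 3 follows from the real case.
\end{proof}

\subsection{The homology of the fixed point spaces}

In this subsection, either $E=\MR$ and $k$ is arbitrary, or $E=\kR$ and $k\leq3$. Let $l_j$ be the rank of $\pi_{2j}E^e$. By \eqref{eq:even}, we have $\pi_0F_k\cong\pi_0U_k$. Hence $W_k'$ has underlying space $U_k'$ and fixed point space $F_k'$.

\begin{Def}
Let $P$ be a product of projective spaces, of total dimension $j$. A class $\xi\in\Omega^k(P)$ with zero constant term defines an equivariant map $f_\xi:P(\C)\to W_k'$. A \emph{projective cycle} of dimension $j$ is a formal integral combination $c$ of such pairs $(P,\xi)$. Pushing forward fundamental classes gives its \emph{complex class} $[c]_\C\in H_{2j}(U_k';\Z)$ and its \emph{real class} $[c]_\R\in H_j(F_k';\F)$.
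\end{Def}

The product $(P,\xi)\cdot(P',\xi')=(P\times P',\xi+\xi')$ corresponds to the Pontryagin product, for both classes. We use the following non-equivariant results. They are due to Wilson and Ravenel--Wilson for $\MU$ \cite{Wil,RW}. For $\kR$, the spaces $U'_k$ are $BU$, $BSU$ and $BU\langle6\rangle$, and we refer to \cite[\S2]{AHS}.

\begin{thm}\label{thm:wilson}
The groups $H_*(U_k';\Z)$ are torsion-free, vanish in odd degrees, and are spanned by complex classes of projective cycles. They form a polynomial ring, except possibly when $E=\kR$ and $k=3$.
\end{thm}

The rational homology of $U_k'$ is free on its rational homotopy. So the mod 2 Poincar\'e series of $U_k'$ is $p_k(t^2)$, where
\[ p_k(t)=\prod_{d\geq1}(1-t^d)^{-l_{d-k}}. \]
In the polynomial case there are $l_{d-k}$ generators of degree $2d$. For $\MR$, the next result is a consequence of the theorem of Hill and Hopkins \cite{HH}.

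\begin{Prop}\label{prop:pure}
If the complex classes of a family of projective cycles of dimension $j$ form a basis of $H_{2j}(U_k';\F)$, then their real classes form a basis of $H_j(F_k';\F)$.
\end{Prop}
\begin{proof}
We argue by induction on $j$, for all permitted $k$ at once. The case $j=0$ is clear. All coefficients in this proof are $\F$.

\step{1}{We have $\dim H_j(F_k')\leq\dim H_{2j}(U_k')$.}
The cofiber sequence $C_{2+}\to S^0\to S^\sigma$ and \eqref{eq:even} give a fiber sequence
\[ BF_{k-1}\longrightarrow F_k'\longrightarrow U_k' \]
with simply connected base. Choose projective cycles representing polynomial generators of $H_*(U_{k-1}')$, and apply the induction hypothesis to their monomials. We find that, in degrees less than $j$, the algebra $H_*(F_{k-1})$ is the tensor product of two factors. The first is the group ring of a free abelian group of rank $l_{1-k}$. The second is a polynomial ring with $l_{d+1-k}$ generators of degree $d$, for each $d\geq1$.

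The groups $\operatorname{Tor}^{H_*(F_{k-1})}(\F,\F)$ of total degree at most $j$ depend only on this range of degrees. They therefore agree with an exterior algebra having $l_{d-k}$ generators of total degree $d$, for each $d\geq1$. By the bar and Serre spectral sequences, $\dim H_j(F_k')$ is at most the coefficient of $t^j$ in
\[ \prod_{d\geq1}(1+t^d)^{l_{d-k}}\cdot p_k(t^2)=p_k(t). \]
This coefficient is $\dim H_{2j}(U_k')$.

\step{2}{If $c$ has dimension $j$ and $[c]_\C\neq0$ mod $2$, then $[c]_\R\neq0$.}
We use Borel cohomology $H^*_{C_2}$, with $H^*_{C_2}(\mathrm{pt})=\F[z]$. By Theorem \ref{thm:wilson}, the maps $f_\xi^*$ are jointly injective on $H^*(U_k')$. The action on $H^*(P(\C))$ is trivial, and the Borel spectral sequence of $P(\C)$ degenerates. The same therefore holds for $W_k'$, so every class of $H^*(U_k')$ lifts to $H^*_{C_2}(W_k')$.

For a projective cycle $b$ of dimension $i$, equivariant integration gives an $\F[z]$-linear map
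\[ \textstyle\int_b:H^*_{C_2}(W_k')\to\F[z] \]
of degree $-2i$. It vanishes in degrees below $2i$, and it is evaluation on $[b]_\C$ in degree $2i$.

For each $i<j$, fix a set $B_i$ of projective cycles whose complex classes form a basis of $H_{2i}(U_k')$. Choose $y\in H^{2j}_{C_2}(W_k')$ with $\int_cy=1$. For $i=j-1,\dots,0$ in turn, add to $y$ a class of the form $z^{2j-2i}y'$, with $y'$ of degree $2i$, so that $\int_by=0$ for all $b\in B_i$. Each correction leaves the integrals over cycles of larger dimension unchanged.

Write the restriction of $y$ to the fixed points as $\sum_ay_az^{2j-a}$, with $y_a\in H^a(F_k')$. If $P$ has dimension $i$, the normal bundle of $P(\R)$ in $P(\C)$ is $TP(\R)\otimes\sigma$. The localization formula thus reads
\[ \int_{(P,\xi)}y=z^{2j-2i}\sum_{a\leq i}\big\langle f_\xi^*y_a\cdot\bar w_{i-a},[P(\R)]\big\rangle, \]
where $\bar w$ is the inverse of the total Stiefel--Whitney class of $P(\R)$. If $y_a=0$ for all $a<i$, this gives
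\[ \textstyle\int_by=z^{2j-2i}\langle y_i,[b]_\R\rangle \]
for every projective cycle $b$ of dimension $i$. For $i<j$, the real classes of $B_i$ span $H_i(F_k')$ by the induction hypothesis. We deduce successively that $y_0,\dots,y_{j-1}$ vanish. Then $1=\int_cy=\langle y_j,[c]_\R\rangle$.

\smallskip
By Step 2 the real classes of the given family are linearly independent, and by Step 1 they form a basis.
\end{proof}

\section{Algebraizable classes}\label{sec:main}

We now return to $E=\MR$. Proposition \ref{prop:hilb} gives the homotopy type of $\HH(\R)$, and Proposition \ref{prop:pure} gives generators for its homology. We represent these generators by regular maps and then apply Corollary \ref{cor:NT}.

\subsection{Representing cobordism classes by finite covers}

\begin{Lemma}\label{lem:finite}
Let $P$ be a product of projective spaces, of dimension $n$. Every element of $\Omega^r(P\times\PP^r)$ is a difference of two classes $[Z\to P\times\PP^r]$, where $Z$ is smooth and $Z\to P$ is finite and flat.
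\end{Lemma}
\begin{proof}
The classes $[Z]$ of this kind are closed under sums, so it suffices to show that they generate the group. By the projective bundle formula, the group is generated by products of a class $[T]\in\LL$, with $T$ smooth projective of some dimension $e$, and $s=r+e$ hyperplane classes. Such a product has the form
\[ \pi_*\big(c_1(L_1)\cdots c_1(L_s)\big),\qquad \pi:Q=T\times P\times\PP^r\to P\times\PP^r, \]
where the line bundles $L_i$ are globally generated. Note that $Q$ has relative dimension $s$ over $P$. Choose a very ample line bundle $A$ on $Q$, and set
\[ \tau(m)=\pi_*\prod_{i=1}^sc_1(L_i\otimes A^{m}). \]

Let $F$ be the universal formal group law. Each coefficient of $F(x,[m]y)$ is a polynomial function of $m$ with values in $\LL$. Indeed, this holds over $\LL\otimes\mathbb Q$, where $F$ has a logarithm, and $\LL$ is torsion-free. Since Chern classes are nilpotent, some iterated finite difference of $\tau$ vanishes identically. Hence $\tau(0)$ is an integral combination of values $\tau(m)$ with $m>n$.

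Fix $m>n$. Vanishing on a given integral subvariety of $Q_\C$ of positive dimension imposes at least $m+1$ linear conditions on the sections of $L_i\otimes A^m$. Suppose that $Q'\subseteq Q$ is closed and that its fibers over $P$ have dimension at most $s'$, with $s'\geq1$. These fibers form an $n$-dimensional family. So a general section vanishes on no $s'$-dimensional component of a geometric fiber.

Applying this $s$ times, together with Bertini's theorem, we find real sections of the bundles $L_i\otimes A^m$ whose common zero locus $Z$ is smooth of dimension $n$ and finite over $P$. It is then flat over $P$, and $[Z]=\tau(m)$.
\end{proof}

\subsection{The homology of the Hilbert scheme}

Let $h$ be the hyperplane class of $\PP^r$. The universal family defines a class
\[ [\mathcal Z\to H_{d,N}\times\PP^r]=\sum_{k=0}^r\xi_kh^{r-k},\qquad \xi_k\in\Omega^k(H_{d,N}). \]
Put $\boldsymbol\xi=(\xi_0-d,\xi_1,\dots,\xi_r)$. Since $\mathcal Z$ is flat over $H_{d,N}$, the class $[\mathcal Z]$ pulls back to the class of the induced family along any morphism from a smooth variety for which that family is smooth. In particular, $\boldsymbol\xi$ is compatible with the transition maps of $\HH$, and it is additive under disjoint union.

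At each point of $H_{d,N}$, the class $\xi_0$ has degree $d$. Realizing $\boldsymbol\xi$ and passing to the telescope, we therefore obtain maps
\[ \gamma_\R:\HH(\R)\to\mathbf F,\qquad\gamma_\C:\HH(\C)\to\mathbf U. \]
They induce group homomorphisms on homotopy classes of maps from finite complexes. We will not need to compare them with the equivalences of Proposition \ref{prop:hilb}.

\begin{Prop}\label{prop:gamma}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The map $\gamma_\R$ is an isomorphism on mod 2 homology. The groups $H_*(\HH(\R);\F)$ are spanned by classes $g_*[P(\R)]$, with $P$ a product of projective spaces and $g$ regular.
\item The map $\gamma_\C$ is a homotopy equivalence. The space $\HH(\C)=(\Res\HH_\C)(\R)$ has algebraic homology.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $\mathcal A\subseteq H_*(\HH(\R);\F)$ be the span of the classes in (i), and let $\mathcal B=(\gamma_\R)_*\mathcal A$.

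\step{1}{The subspace $\mathcal B$ is a Hopf subalgebra of $H_*(\mathbf F;\F)$.}
The homology of $P(\R)$ is spanned by products of linear subspaces. So $\mathcal B$ is the sum of the images of the coalgebra maps $(\gamma_\R g)_*$, and it is a subcoalgebra. The disjoint union of regular maps on $P(\R)$ and $P'(\R)$ is a regular map on their product, so $\mathcal B$ is a subalgebra. Since $\mathbf F$ is connected, the recursive formula for the antipode shows that $\mathcal B$ is stable under the antipode.

\step{2}{We have $\mathcal B=H_*(\mathbf F;\F)$.}
By Theorem \ref{thm:wilson}, Proposition \ref{prop:pure} and the K\"unneth formula, $H_*(\mathbf F;\F)$ is spanned by classes $f_*[P(\R)]$, where $f$ realizes a tuple $(\eta_0,\dots,\eta_r)$ with $\eta_k\in\Omega^k(P)$ of zero constant term. By Lemma \ref{lem:finite}, we can write
\[ \sum_k\eta_kh^{r-k}=[Z_1]-[Z_2], \]
where $Z_1$ and $Z_2$ are smooth, and finite and flat over $P$. They have the same degree over $P$, because $\eta_0$ has zero constant term.

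Choose an affine open subvariety $P^\circ\subseteq P$ containing $P(\R)$, for instance the complement of a hypersurface without real points. Over $P^\circ$, each $Z_i$ embeds in $P^\circ\times\PP^r\times\A^N$ for some $N$. Its fibers are local complete intersections, since $Z_i$ and $P$ are smooth. We obtain regular maps $g_1,g_2:P(\R)\to\HH(\R)$ with
\[ f=\gamma_\R g_1-\gamma_\R g_2\quad\text{in }[P(\R),\mathbf F]. \]
Consequently $f_*[P(\R)]$ is obtained from $(\gamma_\R g_1)_*$ and $(\gamma_\R g_2)_*$ by means of the coproduct of $P(\R)$, the antipode and the product. It lies in $\mathcal B$ by Step 1.

\step{3}{We prove (i).}
By Proposition \ref{prop:hilb}, the vector spaces $H_j(\HH(\R);\F)$ and $H_j(\mathbf F;\F)$ have the same finite dimension. By Step 2, the subspace $\mathcal A_j$ of the first surjects onto the second. So $\mathcal A_j$ is the whole space, and $(\gamma_\R)_*$ is bijective.

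\step{4}{We prove (ii).}
We repeat the argument with integral homology, which is torsion-free by Theorem \ref{thm:wilson} and Proposition \ref{prop:hilb}. We replace $P(\R)$ by $P(\C)$, viewed as the real locus of $T=\Res P_\C$.

Choose an affine open subvariety $T^\circ\subseteq T$ containing $T(\R)$. The counit $T^\circ_\C\to P_\C$ is smooth, and it restricts to the identity of $P(\C)$ on $T(\R)$. Pulling back $Z_i$ along it gives a morphism $T^\circ_\C\to(H_{d,N})_\C$, that is, a regular map $T(\R)\to\HH(\C)$.

As in Steps 1 and 2, the classes of such regular maps surject onto $H_*(\mathbf U;\Z)$. A surjection between isomorphic finitely generated abelian groups is bijective. So $\gamma_\C$ is an integral homology isomorphism, and these classes span $H_*(\HH(\C);\Z)$. They then span the mod 2 homology as well. Both spaces are connected infinite loop spaces, so $\gamma_\C$ is a homotopy equivalence.
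\end{proof}

\subsection{Main result: constructing the model}

\begin{thm}\label{thm:model}
Every closed manifold $M$ has a model $X$ for which $\cl_\R:\Omega^k(X)\to\MR^{2k,k}(M)$ and $\cl_\C:\Omega^k(X_\C)\to\MU^{2k}(M)$ are surjective for all $k\geq0$.
\end{thm}
\begin{proof}
Taking disjoint unions, we may assume that $M$ is connected. The case of a point follows from \eqref{eq:even}, so let $r=\dim M\geq1$. Both target groups vanish for $k>r$, and the constant classes in degree $0$ are always in the image. It therefore suffices to reach all elements of the finitely generated groups $[M,\mathbf F]$ and $[M,\mathbf U]$.

\step{1}{We lift generators to the Hilbert scheme.}
The source and target of $\gamma_\R$ are connected infinite loop spaces with finitely generated homotopy groups. By Proposition \ref{prop:gamma}(i), the map $\gamma_\R$ is an isomorphism on $\pi_*\otimes\Z_{(2)}$. By induction over cells and the five lemma, the homomorphism $[K,\HH(\R)]\to[K,\mathbf F]$ is a 2-local isomorphism for every finite complex $K$.

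We can thus choose maps $f_1,\dots,f_a:M\to\HH(\R)$ such that the classes $\gamma_\R f_i$ generate a subgroup of finite odd index in $[M,\mathbf F]$. By Proposition \ref{prop:gamma}(ii), we can also choose maps $f_1',\dots,f_b':M\to\HH(\C)$ such that the classes $\gamma_\C f_i'$ generate $[M,\mathbf U]$.

\step{2}{We make these maps regular.}
By Proposition \ref{prop:gamma}, the space $\HH(\R)^a\times\HH(\C)^b$ has algebraic homology. Corollary \ref{cor:NT} gives a model $X$ of $M$ on which all the $f_i$ and $f'_i$ are homotopic to regular maps. Explicitly, there are an open subvariety $X^\circ\supseteq X(\R)$ and morphisms
\[ g_i:X^\circ\to H_{d,N},\qquad g_i':X^\circ_\C\to(H_{d,N})_\C \]
which induce the homotopy classes of $f_i$ and $f_i'$ on $X(\R)$.

\step{3}{We conclude.}
By the localization sequence for $\Omega^*$, the components of $g_i^*\boldsymbol\xi$ extend to $X$, and those of $g_i'^*\boldsymbol\xi$ extend to $X_\C$. Their realizations on $M$ are the components of $\gamma_\R f_i$ and $\gamma_\C f_i'$. Hence $\cl_\C$ is surjective, and the cokernel of $\cl_\R$ is finite of odd order. By Lemma \ref{lem:cycle}(ii), this cokernel is also killed by $2$, so it vanishes.
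\end{proof}

\begin{thm}\label{thm:criterion}
Let $M$ be a closed manifold.
\begin{enumerate}[label=(\roman*)]
\item A class in $H^k(M;\F)$ is algebraizable if and only if it lies in $\mu(\MR^{2k,k}(M))$.
\item There is a model of $M$ on which every algebraizable class is algebraic. In particular, $M$ has a model with $H^*_\alg=H^*(M;\F)$ if and only if $\mu$ is surjective.
\item The algebraizable classes form a subring of $H^*(M;\F)$.
\item Let $f:M\to M'$ be a continuous map of closed manifolds. Then $f^*$ preserves algebraizable classes. If $f$ is an isomorphism on mod 2 homology, then $f^*$ is a bijection on algebraizable classes.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{lem:cycle}(i), the algebraic classes of any model lie in the image of $\mu$. For the model of Theorem \ref{thm:model}, the same lemma shows that they exhaust this image. This proves (i) and (ii).

Since $\mu$ is a natural ring homomorphism, (iii) and the first claim of (iv) follow. A mod 2 homology isomorphism of finite complexes induces an isomorphism on $[-,F_k]\otimes\Z_{(2)}$, and the image of $\mu$ depends only on this localization. This gives the last claim.
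\end{proof}

Following \cite{BBK}, call a class in $H^{2k}(X(\R);\Z)$ \emph{$\C$-algebraic} if it is the restriction of the class of an algebraic cycle on $X_\C$.

\begin{Cor}\label{cor:complex}
A class in $H^{2k}(M;\Z)$ is $\C$-algebraic on some model of $M$ if and only if it lifts to $\MU^{2k}(M)$. One model serves for all such classes.
\end{Cor}
\begin{proof}
By resolution of singularities, the $\C$-algebraic classes form the image of $\cl_\C$ followed by the Thom map $\MU^{2k}\to H^{2k}(-;\Z)$. Now apply Theorem \ref{thm:model}.
\end{proof}

\subsection{Comparison with Real K-theory in degrees 2 and 3}

In this subsection, $W_k$, $U_k$ and $F_k$ refer to $E=\kR$.

\begin{Lemma}\label{lem:kR}
For $1\leq k\leq3$ and any finite complex $M$, the groups $\MR^{2k,k}(M)$ and $\kR^{2k,k}(M)$ have the same image in $H^k(M;\F)$.
\end{Lemma}
\begin{proof}
One inclusion holds because $\mu$ factors through $\kR$. For the other, it suffices to find $\zeta\in\MR^{2k,k}(W_k)$ such that $\mu(\zeta|_{F_k})$ is the nonzero element of $H^k(F_k;\F)=\F$. Indeed, we can then pull back $\zeta$ along any map $M\to F_k$.

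Choose projective cycles $c_\alpha$, of dimensions $j_\alpha$, whose complex classes form a basis of $H_*(U_k;\Z)$. Their fundamental classes in Real bordism define a map of $\MR$-modules
\[ \bigvee_\alpha\Sigma^{2j_\alpha,j_\alpha}\MR\longrightarrow\MR\wedge W_{k+}. \]
It is an equivalence on underlying spectra by the choice of the $c_\alpha$. On geometric fixed points it is the map $\bigvee_\alpha\Sigma^{j_\alpha}\MO\to\MO\wedge F_{k+}$, which is an equivalence by Proposition \ref{prop:pure}. So it is an equivalence of $C_2$-spectra.

Exactly one $c_\alpha$ has dimension $k$. Let $\zeta$ be the class given by the projection to its summand. Then $\mu(\zeta|_{F_k})$ evaluates to $1$ on $[c_\alpha]_\R$, so it is nonzero.
\end{proof}

\begin{thm}\label{thm:three}
Let $M$ be a closed manifold. A class $x\in H^3(M;\F)$ is algebraizable if and only if $\beta x=\frac{p_1}{2}(V)$ in $H^4(M;\Z)$ for some spin vector bundle $V$ on $M$.
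\end{thm}
\begin{proof}
By Theorem \ref{thm:criterion} and Lemma \ref{lem:kR}, the class $x$ is algebraizable if and only if it lifts along $\mu:F_3\to K(\F,3)$. We identify this map by means of the fiber sequences
\[ F_{k+1}\to F_k\to\Omega^\infty(\Sigma^{2k,k}\mathsf H\underline\Z)^{C_2} \]
given by \eqref{eq:bott}.

We have $F_0=\Z\times BO$. For $k=0$ and $k=1$, the base spaces are $\Z$ and $K(\F,1)$. Since $F_1$ is connected and $F_2$ is simply connected, we get $F_1=BO$ and $F_2=BSO$.

For $k=2$, the base space $B$ has two nonzero homotopy groups, $\pi_2B=\F$ and $\pi_4B=\Z$. The second maps isomorphically to $\pi_4$ of the underlying space $K(\Z,4)$. Since $F_3$ is 2-connected, the map $BSO\to B$ is an isomorphism on $\pi_2$. The underlying map $BSU\to K(\Z,4)$ is an isomorphism on $\pi_4$, and complexification $\pi_4BSO\to\pi_4BSU$ is multiplication by $\pm2$. Hence $BSO\to B$ is multiplication by $\pm2$ on $\pi_4$.

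Passing to 3-connected covers, we see that $F_3$ is the fiber of $\pm2\lambda:B\mathit{Spin}\to K(\Z,4)$, where $\lambda=\frac{p_1}{2}$ generates $H^4(B\mathit{Spin};\Z)$. The fiber of multiplication by $2$ on $K(\Z,4)$ is the Bockstein $\beta:K(\F,3)\to K(\Z,4)$. Therefore
\[ F_3\simeq B\mathit{Spin}\times_{K(\Z,4)}K(\F,3), \]
with the pullback taken along $\lambda$ and $\beta$. The projection to $K(\F,3)$ is an isomorphism on $\pi_3$. It thus represents the nonzero class of $H^3(F_3;\F)$, which is $\mu$. So $x$ lifts to $F_3$ exactly when $\beta x$ lifts along $\lambda$.
\end{proof}

In degree 2, the map $\mu:F_2=BSO\to K(\F,2)$ is $w_2$. The same argument thus recovers the known description of the algebraizable classes of degree 2.

\begin{Question}
Theorem \ref{thm:criterion} identifies the largest subring of $H^*(M;\F)$ of the form $H^*_\alg(X(\R))$. Which smaller subrings occur? Our method produces algebraic cycles but gives no way of excluding them, and we do not know the answer.
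\end{Question}

\section*{Index of notation}

\begin{center}
\begin{tabular}{lll}
$\Be$, $r_\R$, $r_\C$ & Equivariant, real and complex Betti realization & \S1.1\\
$\Phi$ & Geometric fixed points & \S1.1\\
$\MR$, $\kR$ & Real cobordism and connective Real K-theory & \S1.2\\
$W_k$, $U_k$, $F_k$ & $\Omega^\infty\Sigma^{2k,k}E$, its underlying space and its fixed points & \S1.2\\
$\mu$ & The map $E^{2k,k}(M)\to H^k(M;\F)$ & \S1.2\\
$\cl_\R$, $\cl_\C$ & Realization maps on algebraic cobordism & \S1.2\\
$H_{d,N}$, $\HH$ & Hilbert schemes of local complete intersections and their colimit & \S2.2\\
$\mathbf F$, $\mathbf U$ & $F_0'\times F_1\times\dots\times F_r$ and $U_0'\times U_1\times\dots\times U_r$ & \S2.2\\
$[c]_\R$, $[c]_\C$ & Real and complex classes of a projective cycle & \S2.3\\
$\boldsymbol\xi$, $\gamma_\R$, $\gamma_\C$ & The class of the universal family and its realizations & \S3.2
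\end{tabular}
\end{center}

\end{document}
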